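\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{fact}[proposition]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\arb}{\mathrm{arb}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Suc}{\mathrm{Suc}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\pad}{\mathrm{pad}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\be}{\mathbf{e}}

\title{A depth hierarchy theorem for all regular languages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k\ge1$ we determine which regular languages have small $\Sigma_k$ circuits. If a regular language is definable by a $\Sigma_k$ sentence with regular numerical predicates, it has such circuits of polynomial size and constant bottom fan-in. We show that otherwise it is hard on average for $\Sigma_k$ circuits of size $\exp(n^{\delta})$ and bottom fan-in $n^\delta$, for some $\delta>0$. This proves Straubing's conjecture for every class $\Sigma_k$, and we also prove it for the Boolean closures of these classes.

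The proof shows that membership and separation are decidable for every level $\Sigma_k$ of the quantifier alternation hierarchy on words. It also identifies the regular leaf languages whose classes lie in $\Sigma_k^{\mathrm P}$ relative to every oracle.

The lower bound uses random projections, following Rossman, Servedio and Tan. In place of the Sipser functions we use a calculus of hard distributions, which we prove complete.
\end{abstract}

\section{Introduction}

The regular languages in $\mathsf{AC}^0$ have an exact description. They are those definable in first-order logic with order and modular predicates \cite{BCST92}. This description does not say how much depth a given language needs. The depth hierarchy theorems of Sipser, Yao and H{\aa}stad \cite{Sip83,Yao85,Has86}, and their average-case extension by Rossman, Servedio and Tan \cite{RST15}, answer that question for the Sipser functions. Here we answer it for every regular language.

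All words in this paper are nonempty. A $\Sigma_k$ sentence quantifies over the positions of a word in $k$ alternating blocks, the first of them existential. It may test the letter at a position, and it may use \emph{numerical predicates}, which depend only on the positions and the length of the word. We write $\Sigma_k[\arb]$ for the languages definable with arbitrary numerical predicates. These correspond to polynomial-size circuits with $k$ layers of unbounded fan-in above a layer of constant fan-in. We write $\Sigma_k[\reg]$ when only the predicates
\[
x<y,\qquad y=x+1,\qquad x\text{ is first},\qquad x\text{ is last},\qquad x\equiv i \pmod d
\]
are allowed, and $\mathrm B\Sigma_k$ for Boolean combinations of $\Sigma_k$ sentences. Straubing \cite{Str94} conjectured that irregular predicates never help to define a regular language. Our main result confirms this at every level.

\begin{theorem}\label{thm:main}
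For every $k\ge1$, the regular languages in $\Sigma_k[\arb]$ are exactly those in $\Sigma_k[\reg]$, and the regular languages in $\mathrm B\Sigma_k[\arb]$ are exactly those in $\mathrm B\Sigma_k[\reg]$.
\end{theorem}

\paragraph{Applications.}
The first application is to automata theory. A language \emph{separates $K_1$ from $K_2$} if it contains $K_1$ and is disjoint from $K_2$.

\begin{theorem}\label{thm:decide}
For every $k\ge1$ and each of the classes $\Sigma_k[\reg]$, $\Sigma_k[<]$ and $\Sigma_k[<,+1,\mathrm{first},\mathrm{last}]$, it is decidable whether some language of the class separates one given regular language from another. In particular, membership in each class is decidable.
\end{theorem}

The second is to structural complexity. The leaf class $\mathrm{Leaf}^O(L)$ is defined in Section~\ref{sec:leaf}.

\begin{theorem}\label{thm:leaf}
A regular language $L$ satisfies $\mathrm{Leaf}^O(L)\subseteq\Sigma_k^{\mathrm P,O}$ for all oracles $O$ if and only if $L\in\Sigma_k[\reg]$.
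\end{theorem}

\subsection{Previous work}

The conjecture was known for full first-order logic \cite{BCST92} and at the first level \cite{Str94,MPT00}. The closest earlier work is by Barloy, Cadilhac, Paperman and Zeume \cite{BCPZ22}. They proved it for $\Sigma_2$ and languages with a neutral letter, by combining an algebraic characterization of $\Sigma_2[<]$ with a top-down circuit lower bound. To our knowledge it was open for $\Sigma_k$ with $k\ge3$ and for $\mathrm B\Sigma_k$ with $k\ge2$.

\subsection{Our main lower bounds}

Consider Boolean functions on $A^n$, where $A$ is a finite alphabet. Let $\Sigma_0(q)=\Pi_0(q)$ consist of the functions that depend on at most $q$ positions. For $j\ge1$, a $\Sigma_j(q)$ function is an OR of at most $2^q$ functions in $\Pi_{j-1}(q)$, and a $\Pi_j(q)$ function is an AND of at most $2^q$ functions in $\Sigma_{j-1}(q)$. A $\Sigma_k[\arb]$ sentence defines functions in $\Sigma_k(O(\log n))$.

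\begin{theorem}[First main lower bound]\label{thm:first}
Let $K_1,K_2\subseteq A^+$ be disjoint regular languages such that no language in $\Sigma_k[\reg]$ separates $K_1$ from $K_2$. Then there is $\delta>0$ with the following property. For infinitely many $n$ there are random words $X\in K_1\cap A^n$ and $Y\in K_2\cap A^n$ such that
\[
\E f(X)\le \E f(Y)+n^{-\delta}\qquad\text{for all } f\in\Sigma_k(n^\delta).
\]
\end{theorem}

\begin{theorem}[Second main lower bound]\label{thm:second}
Let $K_1,K_2\subseteq A^+$ be disjoint regular languages such that no language in $\mathrm B\Sigma_k[\reg]$ separates $K_1$ from $K_2$. For every $m$ there is $\delta>0$ such that, for infinitely many $n$, no Boolean combination of $m$ functions in $\Sigma_k(n^\delta)$ separates $K_1\cap A^n$ from $K_2\cap A^n$.
\end{theorem}

Languages in $\mathrm B\Sigma_k[\reg]$ are regular. Theorem~\ref{thm:main} therefore follows by taking $K_2$ to be the complement of $K_1$.

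\paragraph{Scope.}
The exponent $\delta$ depends on $k$ and on the languages, and we give no useful bound on it. The hard distributions are not uniform. Straubing's conjecture also has a form with modular quantifiers, which implies $\mathsf{ACC}^0\ne\mathsf{NC}^1$. We do not address that form.

\section{Application \#1: Deciding quantifier alternation}

\subsection{Background: The dot-depth problem}

Cohen and Brzozowski introduced the dot-depth hierarchy in 1971 \cite{CB71}. Its levels are the classes $\mathrm B\Sigma_k[<,+1,\mathrm{first},\mathrm{last}]$ \cite{Tho82}, and its half levels are the corresponding $\Sigma_k$ classes. Deciding membership in these classes is a long-standing problem. Place and Zeitoun solved separation for $\Sigma_2$ and membership for $\Sigma_3$ \cite{PZ19}. Place solved separation for $\Sigma_3$ and membership for $\Sigma_4$ \cite{Pla18}. Membership is also decidable for $\mathrm B\Sigma_3$ \cite{PZ24}. A solution for all $\Sigma_k$ was announced in \cite{BCPS25} and, to our knowledge, withdrawn; we use nothing from it.

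\subsection{This work: Every half level is decidable}

We show that inseparability always has a finite certificate. Separability has one too, namely a sentence, so Theorem~\ref{thm:decide} follows by searching for both. Almeida, Kl\'{\i}ma and Kunc \cite{AKK18} proposed this route, with $\omega$-terms as certificates. The proof is in Section~\ref{sec:decide}.

Since $\Sigma_k\subseteq\mathrm B\Sigma_k\subseteq\Sigma_{k+1}$, the dot-depth of a star-free language can now be computed to within one. We do not obtain a decision procedure for $\mathrm B\Sigma_k$ itself.

\section{Application \#2: Leaf languages and the polynomial hierarchy}\label{sec:leaf}

\subsection{Background: Balanced leaf classes}

The class $\mathrm{Leaf}^O(L)$ consists of the sets $\{z: g(z,1)\,g(z,2)\cdots g(z,\ell(z))\in L\}$. Here the letter $g(z,i)$ and the binary number $\ell(z)\ge1$ are computable in polynomial time with oracle $O$. Low dot-depth places this class low in the polynomial hierarchy \cite{BV98}. Gla{\ss}er \cite{Gla07} showed that the converse fails for dot-depth itself. By Theorem~\ref{thm:leaf}, it holds once modular predicates are added.

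\subsection{This work: An exact criterion}

\begin{proof}[Proof of Theorem~\ref{thm:leaf} assuming Theorem~\ref{thm:first}]
If $L\in\Sigma_k[\reg]$, evaluate the sentence with positions written in binary. This is a $\Sigma_k^{\mathrm P,O}$ computation.

Suppose $L\notin\Sigma_k[\reg]$. Let $O$ encode a word $w_n\in A^n$ for each $n$, on disjoint sets of queries. The set of binary numbers $n$ with $w_n\in L$ belongs to $\mathrm{Leaf}^O(L)$. Fix all of $O$ except $w_n$. A $\Sigma_k^{\mathrm P}$ oracle machine on input $n$ then computes a $\Sigma_k(\mathrm{polylog}\,n)$ function of $w_n$, because the oracle answers can be guessed in its last quantifier block. By Theorem~\ref{thm:first} there are arbitrarily large $n$ for which it errs on some $w_n$. We defeat the machines one at a time, always choosing $n$ beyond the queries fixed so far.
\end{proof}

\section{Our techniques}

\subsection{Background: Lower bounds via random projections}

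A projection replaces each input variable by a constant or a literal, and may send many variables to the same new variable. Rossman, Servedio and Tan \cite{RST15} design random projections with three properties: the circuit simplifies, the target keeps its structure, and the projection completes to the intended input distribution. Their projections are tailored to the Sipser functions. For an arbitrary regular language, the hard structure must first be found.

\subsection{Our main technique: A complete calculus of projections}

Suppose that $\Sigma_{j-1}$ circuits accept a random word $Y$ hardly more often than a random word $X$. Write down $N$ independent copies of $X$. We show that a $\Sigma_j$ circuit which accepts this word will usually still accept after a random copy is replaced by $Y$. The proof projects each copy to one Boolean variable that chooses between two samples of $X$. The three properties take the following form.
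\begin{itemize}
\item \textbf{The projection completes to the input distribution.} Uniform values for the new variables give $N$ independent copies of $X$.
\item \textbf{The circuit simplifies.} After projection, the identity of the first accepting gate below the output has small total influence. So one gate typically survives the resampling of a block, and the hypothesis on $X$ and $Y$ applies to that gate. This is a probabilistic relative of the top-down argument in \cite{BCPZ22}.
\item \textbf{The target keeps its structure.} If $X$ acts idempotently on an automaton, the effect of the replacement does not depend on which inner copy is replaced.
\end{itemize}
This insertion step is one of five rules for deriving finite trees of hard distributions, which we call \emph{patterns}. It is the circuit counterpart of the Pin--Weil inequality \cite{PW97} and of the closure rules of Place and Zeitoun \cite{PZ19} and Place \cite{Pla18}.

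The larger part of the proof shows that the rules derive every pair that logic fails to separate. An insertion at level $j$ needs a certificate at level $j-1$, whose words must themselves support insertions at level $j$. We resolve this circularity by allowing patterns of unbounded height and strengthening the induction hypothesis in the style of Tait's reducibility method \cite{Tai67}. The word decomposition in Section~\ref{sec:exhaust} adapts the factorization theorems of Simon \cite{Sim90} and Colcombet \cite{Col13}.

\section{Preliminaries}

\subsection{Basic mathematical tools}

\begin{fact}[\cite{LMN93,Bop97}]\label{fact:inf}
If $f:\{0,1\}^N\to\{0,1\}$ has a circuit of size $T$ and depth $D$, then $\sum_{t=1}^N\Pr_z[f(z)\ne f(z\oplus e_t)]=O(\log T)^{D-1}$ for uniform $z$.
\end{fact}

Let $P$ be a finite semigroup, and let $P^1$ be $P$ with an identity adjoined. We call $a$ a \emph{factor} of $b$ if $b\in P^1aP^1$. A \emph{$\mathcal J$-class} is a maximal set of mutual factors. We use the standard \emph{stability} property: if $ab$ is in the $\mathcal J$-class of $a$ then $a\in abP^1$, and symmetrically on the other side. There is an integer $\omega\ge2$ such that $a^\omega$ is idempotent for all $a\in P$.

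\begin{fact}\label{fact:H}
Suppose $P$ has a partial order compatible with multiplication. If $a\le b$, $b\in aP^1$ and $a\in P^1b$, then $a=b$.
\end{fact}
\begin{proof}
Write $b=au$ and $a=vb$. Then $a=v^\omega au^\omega$, so $au^\omega=a$. Hence $a\le b=au\le au^2\le\dots\le au^\omega=a$.
\end{proof}

\begin{fact}\label{fact:blocks}
There is $K=K(P)$ such that every sequence over $P$ splits into at most $K$ consecutive blocks, each of which either has length one, or has length at least three and an idempotent product.
\end{fact}
\begin{proof}
Take such a splitting with the fewest blocks. Color each pair of block boundaries by the product between them. If there are too many blocks, Ramsey's theorem gives four boundaries with all pairs of one color. That color is idempotent, so we can merge at least three blocks.
\end{proof}

\subsection{Notation}

In Sections~\ref{sec:patterns}--\ref{sec:complete} we fix $k\ge1$, a finite alphabet $B$, and a morphism $\eta:B^+\to S$ to a finite semigroup with $\eta(B)=\eta(B^2)=S$. Then $\eta(B^\ell)=S$ for all $\ell\ge1$. We call $\eta(x)$ the \emph{value} of $x$.

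For random words of equal length, write $X\sqsubseteq_j^{q,\varepsilon}Y$ if $\E f(X)\le\E f(Y)+\varepsilon$ for all $f\in\Sigma_j(q)$. Errors add when such relations are chained. By a hybrid argument they also add when independent words are concatenated. The relation is preserved by mixtures, and by any map in which each output letter depends on at most one input letter. Since $\Pi_{j-1}(q)\subseteq\Sigma_j(q)$,
\begin{equation}\label{eq:rev}
X\sqsubseteq_j^{q,\varepsilon}Y\quad\Longrightarrow\quad Y\sqsubseteq_{j-1}^{q,\varepsilon}X .
\end{equation}

\subsection{Preorders on words}

Let $\cC_{0,r}=\cC_{j,0}=\{\emptyset,B^+\}$. For $j\ge1$, let $\cC_{j,r+1}$ be the closure under union and intersection of the following languages: the members of $\cC_{j,r}$, the complements of members of $\cC_{j-1,r}$, the singletons $\{b\}$ for $b\in B$, and the concatenations $LL'$ with $L,L'\in\cC_{j,r}$. Each $\cC_{j,r}$ is a finite set of regular languages.

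Write $x\preceq_{j,r}z$ if every member of $\cC_{j,r}$ containing $x$ contains $z$. We call $j$ the \emph{level} and $r$ the \emph{rank}. The relation shrinks as $r$ grows.

\begin{fact}\label{fact:pre}
Let $j,r\ge1$.
\begin{enumerate}
\item[(a)] If $b$ is a letter and $b\preceq_{j,r}z$, then $z=b$.
\item[(b)] If $xy\preceq_{j,r+1}z$, then $z=z_1z_2$ with $x\preceq_{j,r}z_1$ and $y\preceq_{j,r}z_2$.
\item[(c)] If $x\preceq_{j,r+1}z$, then $z\preceq_{j-1,r}x$.
\end{enumerate}
\end{fact}
\begin{proof}
Use singletons for (a) and complements for (c). For (b), concatenate the smallest members of $\cC_{j,r}$ containing $x$ and $y$.
\end{proof}

\section{Patterns and their basic properties}\label{sec:patterns}

A \emph{pattern} is a finite rooted tree with a value in $S$ at each node and a level in $\{1,\dots,k\}$ on each edge. A \emph{$j$-child} of a pattern is a subtree attached to its root by an edge of level $j$. We identify $s\in S$ with the one-node pattern.

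Define $a\le b$ recursively: the roots have the same value, and for every $j$, each $j$-child of $a$ is $\le$ some $j$-child of $b$. We identify $a$ and $b$ when $a\le b\le a$. The \emph{product} $ab$ has as root value the product of the root values. Its $j$-children are all products of a $j$-child of $a$ and a $j$-child of $b$. This operation is associative and monotone, so the patterns of height at most $D$ form a finite ordered semigroup $\cP_D$.

For a set $T$ of patterns, ${\downarrow}T$ is its downward closure. Let $E_j(a)$ be the downward closure of the set of $j$-children of $a$. Then $E_j(ab)={\downarrow}(E_j(a)E_j(b))$. For finite $T$, let $a[j\to T]$ be $a$ with the members of $T$ added as $j$-children. By convention $a[0\to T]=a$. We will often use
\begin{equation}\label{eq:mult}
(ab)[j\to TT']\le a[j\to T]\cdot b[j\to T'].
\end{equation}

\begin{definition}
The \emph{derivable} patterns form the least set closed under these rules, where $1\le j\le k$.
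\begin{enumerate}
\item[(R1)] A pattern whose nodes all have the same value is derivable.
\item[(R2)] If $a\le b$ and $b$ is derivable, so is $a$.
\item[(R3)] If $a$ and $b$ are derivable, so is $ab$.
\item[(R4)] \emph{Reversal.} If $a$ is derivable and $\alpha\in E_j(a)$, then $\alpha[j-1\to a]$ is derivable.
\item[(R5)] \emph{Insertion.} If $f$ is idempotent and both $f$ and $\mu[j-1\to f]$ are derivable, then $f[j\to E_j(f)\,\mu\,E_j(f)]$ is derivable.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:many}
Let $f$ be derivable and idempotent. Let $T$ be a finite set with $\mu[j-1\to f]$ derivable for each $\mu\in T$. Then $f[j\to E_j(f)\,T\,E_j(f)]$ is derivable.
\end{lemma}
\begin{proof}
Assume $T\neq\emptyset$, and let $f_\mu$ be the pattern that (R5) gives for $\mu$. We have $f_\mu\ge f$. Since $f^2=f$, also $ff_\mu\ge f_\mu$ and $f_\mu f\ge f_\mu$. So the product of all the $f_\mu$ is at least each of them, and hence at least the required pattern.
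\end{proof}

A \emph{$(q,\ell)$-realization} of a pattern assigns a random word $X_v\in B^\ell$ to each node $v$. The word $X_v$ must always have the value of $v$. Each edge of level $j$ from $v$ to a child $v'$ must satisfy $X_v\sqsubseteq_j^{q,1/q}X_{v'}$. The next two sections prove the following.

\begin{proposition}[Soundness]\label{prop:sound}
For each derivable pattern there is $c$ such that it has a $(q,\ell)$-realization for all $q\ge2$ and $\ell\ge q^c$.
\end{proposition}

\begin{proposition}[Completeness]\label{prop:complete}
For each $m$ there is $r$ with the following property. If $u_0\preceq_{k,r}u_1\preceq_{k,r}\dots\preceq_{k,r}u_m$, then the path with values $\eta(u_0),\dots,\eta(u_m)$, rooted at the first and with all edges of level $k$, is derivable.
\end{proposition}

\section{Derivable patterns are hard: random projections}

\subsection{The circuit simplifies}

Let $X$ be a random word in $B^\ell$, and let $x=x_1\cdots x_N$ consist of $N$ independent copies of $X$. Write $x^{t\to y}$ for $x$ with block $t$ replaced by $y$. Let $F=\bigvee_{g}G_g$ be a $\Sigma_j(q)$ function, where $1\le g\le2^q$ and $G_g\in\Pi_{j-1}(q)$. Let $\varphi(x)$ be the least $g$ with $G_g(x)=1$, or $0$ if there is none.

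\begin{lemma}\label{lem:proj}
If $x'$ is a further independent copy of $X$, then $\sum_{t=1}^N\Pr[\varphi(x)\ne\varphi(x^{t\to x'})]=O_j(q^{j+4})$.
\end{lemma}
\begin{proof}
Draw independent copies $x_t^0,x_t^1$ of $X$ for each $t$, and define the random projection
\[
\rho(z)=x_1^{z_1}x_2^{z_2}\cdots x_N^{z_N},\qquad z\in\{0,1\}^N.
\]
For uniform $z$, the pair $(\rho(z),\rho(z\oplus e_t))$ is distributed as $(x,x^{t\to x'})$.

Fix $\rho$. Each of the $q+1$ bits of $\varphi$ is an OR of functions $G_g\wedge\bigwedge_{g'<g}\neg G_{g'}$. After projection, each bottom function depends on at most $q$ of the variables $z_t$, so it is a DNF with at most $2^q$ terms. Each bit of $\varphi\circ\rho$ thus has a circuit of depth $j+4$ and size $2^{O_j(q)}$. Apply Fact~\ref{fact:inf} to each bit, sum over the bits, and average over $\rho$.
\end{proof}

\begin{lemma}[Insertion]\label{lem:insert}
Let $Y$ be a random word in $B^\ell$. If $j\ge2$, assume $Y\sqsubseteq_{j-1}^{q,\varepsilon}X$. Let $t$ be uniform in $\{2,\dots,N-1\}$, with $x,Y,t$ independent. Then
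\[
x\sqsubseteq_j^{q,\varepsilon'}x^{t\to Y},\qquad\text{where }\varepsilon'=\varepsilon+\frac{O_j(q^{j+4})}{N-2}.
\]
\end{lemma}
\begin{proof}
If $j=1$, the gate $G_{\varphi(x)}$ reads at most $q$ blocks. It reads block $t$ with probability at most $q/(N-2)$.

Let $j\ge2$, and put $g=\varphi(x^{t\to x'})$. Then $\Pr[g\ne0]=\Pr[F(x)=1]$. Condition on $t$, on $x'$ and on the blocks other than $x_t$. This fixes $g$ and leaves the distributions of $x_t$ and $Y$ unchanged. If $g\ne0$, then $\neg G_g$ is a $\Sigma_{j-1}(q)$ function of block $t$. Therefore
\begin{align*}
\Pr[g\ne0,\ G_g(x^{t\to Y})=0]&\le\Pr[g\ne0,\ G_g(x)=0]+\varepsilon\\
&\le\Pr[\varphi(x)\ne\varphi(x^{t\to x'})]+\varepsilon .
\end{align*}
If $g\ne0$ and $G_g(x^{t\to Y})=1$, then $F(x^{t\to Y})=1$. Lemma~\ref{lem:proj} finishes the proof.
\end{proof}

\subsection{The target keeps its structure: Proof of Proposition~\ref{prop:sound}}

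A realization can be lengthened. In all of its words, replace the last letter $b$ by a fixed word of the desired length and of value $\eta(b)$. So it suffices to give, for each $q$, a realization of some length $q^{O(1)}$.

We use induction on the derivation. For (R1), use one letter at every node. For (R2), map $a$ into $b$ and pull the realization back. For (R3), concatenate independent realizations with parameter $2q$. Rule (R4) follows from \eqref{eq:rev}.

For (R5), let $N=Cq^{j+5}$ for a large constant $C$, and let $q'=4Nq$. Take a realization of $\mu[j-1\to f]$ with parameter $q'$. If $j=1$, take realizations of $\mu$ and $f$ of a common length. Let $Y$ and $X$ be the words at the roots of $\mu$ and $f$. Concatenating $N$ independent copies of the realization of $f$ realizes $f^N=f$, with errors at most $N/q'$. Its root word is $x=x_1\cdots x_N$.

It remains to attach a child $\nu\mu\nu'$ for each $\nu,\nu'\in E_j(f)$. Fix $t\in\{2,\dots,N-1\}$. Since $f^{t-1}=f^{N-t}=f$, there are $j$-children $\nu_i$ of $f$ with
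\[
\nu\le\nu_1\cdots\nu_{t-1},\qquad \nu'\le\nu_{t+1}\cdots\nu_N .
\]
Concatenate independent realizations of $\nu_1,\dots,\nu_{t-1},\mu,\nu_{t+1},\dots,\nu_N$, all taken from the realization above. This realizes $\nu\mu\nu'$ with errors at most $N/q'$. Its root word $Z_t$ satisfies $x^{t\to Y}\sqsubseteq_j^{q,N/q'}Z_t$.

Now mix these realizations over uniform $t$. By Lemma~\ref{lem:insert}, the error on the new edge is at most
\[
\frac1{q'}+\frac{O_j(q^{j+4})}{N-2}+\frac N{q'}\le\frac1q .
\]
The length is $N\cdot (q')^{O(1)}=q^{O(1)}$. \qed

\section{Inseparable words yield derivable patterns}\label{sec:complete}

\subsection{Ratings}

A rating attaches patterns to words in a way that survives a bounded number of cuts.

\begin{definition}
A \emph{rating} is a sequence $\cU=(\cU_r)_{r\ge1}$ of subsets of $B^+\times\cP_D$, for some $D$ independent of $r$, such that:
\begin{enumerate}
\item[(U1)] $\cU_{r+1}\subseteq\cU_r$.
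\item[(U2)] If $(xy,a)\in\cU_{r+1}$, then $a\le bc$ for some $(x,b),(y,c)\in\cU_r$.
\item[(U3)] If $(x,a)\in\cU_r$ and $x$ is a letter, then every node of $a$ has value $\eta(x)$.
\end{enumerate}
\end{definition}

We multiply pairs componentwise. The \emph{letter rating} is $\cB_r=\{(b,\eta(b)):b\in B\}$. The union of two ratings is a rating. So is $\cU^+$, where $\cU^+_r$ consists of all nonempty products of pairs in $\cU_r$. For a rating $\cV$ and a level $j\ge1$, define the \emph{successors} of $x$ by
\[
\Suc_r^{j,\cV}(x)=\{\mu:\ (z,\mu)\in\cV_r\text{ for some $z$ with }x\preceq_{j,r}z\}.
\]
This set shrinks as $r$ grows. It depends only on which members of $\cC_{j,r}$ contain $x$. By Fact~\ref{fact:pre}(b) and (U2),
\begin{equation}\label{eq:cut}
\Suc_{r+1}^{j,\cV}(xy)\subseteq{\downarrow}\big(\Suc_r^{j,\cV}(x)\,\Suc_r^{j,\cV}(y)\big).
\end{equation}
The \emph{extension} $\cU[j\to\cV]$ is given by
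\[
\cU[j\to\cV]_r=\{(x,a[j\to T]):\ (x,a)\in\cU_r,\ T\subseteq\Suc_r^{j,\cV}(x)\}.
\]
It is a rating, by \eqref{eq:mult}, \eqref{eq:cut} and Fact~\ref{fact:pre}(a). Extensions commute with one another, and $\cU[j\to\cV][j\to\cV']=\cU[j\to\cV\cup\cV']$.

\begin{definition}
A rating $\cU$ is \emph{$0$-good} if, for some $r$, all patterns in $\cU_r$ are derivable. A \emph{$j$-list} is a finite, possibly empty, list $\be$ of pairs $(i,\cV)$ in which $1\le i\le j$ and $\cV$ is an $(i-1)$-good rating. Let $\cU[\be]$ be the result of applying all the extensions $[i\to\cV]$ in the list. The rating $\cU$ is \emph{$j$-good} if $\cU[\be]$ is $0$-good for every $j$-list $\be$.
\end{definition}

This is a definition by recursion on $j$. The patterns of a $j$-good rating may have edges of any level up to $k$; only the new extensions are restricted.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] A $j$-good rating is $i$-good for $i\le j$. The union of two $j$-good ratings is $j$-good.
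\item[(b)] If $\cU$ is $j$-good and $\be$ is a $j$-list, then $\cU[\be]$ is $j$-good.
\item[(c)] Let $\cU$ be $j$-good and let $\cU'$ be a rating. Suppose that for each $r$ there is $r'$ such that every $(x,a)\in\cU'_{r'}$ has $a\le b$ for some $(x,b)\in\cU_r$. Then $\cU'$ is $j$-good.
\item[(d)] $\cB$ is $k$-good.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds because extension distributes over union, and (b) holds by concatenating lists. For (c), take $r'\ge r$ and use (R2), noting that successor sets shrink with the rank. For (d), every pattern in $\cB[\be]$ is derivable by (U3) and (R1).
\end{proof}

\begin{proposition}\label{prop:plus}
Let $0\le j\le k$. If $\cU$ is $j$-good, then $\cU^+$ is $j$-good.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:complete} assuming Proposition~\ref{prop:plus}]
The rating $\cU^0=\cB^+$ is $k$-good, and at every rank it consists of the pairs $(x,\eta(x))$. By Lemma~\ref{lem:basic}, each $\cU^{i+1}=\cB^+[k\to\cU^i]$ is $k$-good. The path in question occurs in $\cU^m_r$, and $\cU^m$ is $0$-good.
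\end{proof}

We prove Proposition~\ref{prop:plus} by induction on $j$. The case $j=0$ is (R3). For the rest of this section, fix $j\ge1$ and assume the proposition for $j-1$ and all ratings. Fix a $j$-good rating $\cU$. The entries of level $j$ in a $j$-list can be merged by taking their union. It therefore suffices to fix a $(j-1)$-good rating $\cV$ and prove that
\begin{equation}\label{eq:goal}
\cU^+[j\to\cV]\text{ is $(j-1)$-good.}
\end{equation}
We define ratings $\cW^0,\cW^1,\dots$, show that each is $(j-1)$-good, and show that one of them dominates $\cU^+[j\to\cV]$.

\subsection{The stages}

Write $\Suc_r$ for $\Suc_r^{j,\cV}$. Let $\cP=\cP_D$, where $D$ exceeds the heights of all patterns in $\cU$ and $\cV$. Say that $a$ \emph{covers $x$ at rank $t$} if $\Suc_t(x)\subseteq E_j(a)$; equivalently, $a[j\to\Suc_t(x)]=a$. Covering persists at larger ranks. By \eqref{eq:cut}, if $a$ covers $x$ and $b$ covers $y$ at rank $t$, then $ab$ covers $xy$ at rank $t+1$.

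A \emph{run} is a nonempty sequence of pairs $(y_1,b_1),\dots,(y_n,b_n)$. It is \emph{tame} if, whenever $e=b_i\cdots b_{i'}$ is idempotent, $eb_i=b_i$ and $b_{i'}e=b_{i'}$. A run of length one is tame, and so is any consecutive part of a tame run. The \emph{$t$-closure} of the run is
\[
\big(y_1\cdots y_n,\ (b_1\cdots b_n)[j\to\Suc_t(y_1\cdots y_n)]\big).
\]

\begin{definition}
Let $r\ge1$ and $R\ge2r+4$. Put
\[
W_0(R,r)=\{(x,a[j\to\Suc_t(x)]):\ (x,a)\in\cU_r,\ r\le t\le R\}.
\]
For $s\ge1$, an element of $W_s(R,r)$ is the $t$-closure of a tame run over $W_{s-1}(R,r)$, where
\[
sR+2r\le t\le(s+1)R-2,
\]
optionally multiplied on the left, and optionally on the right, by one element of $W_{s-1}(R,r)$. Let $\cW^s_r=\bigcup_{R\ge2r+4}W_s(R,r)$.
\end{definition}

\begin{lemma}\label{lem:stages}
If $(x,a)\in W_s(R,r)$, then $a$ covers $x$ at rank $(s+1)R$. For $s\ge1$, the set $W_s(R,r)$ contains all products of one or two elements of $W_{s-1}(R,r)$. Each $\cW^s$ is a rating.
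\end{lemma}
\begin{proof}
The first claim is clear for $s=0$. For $s\ge1$, each of the at most three factors covers at rank $(s+1)R-2$. It follows that the $t$-closure of a run of length one is its only element, which gives the second claim. Properties (U1) and (U3) follow by induction on $s$.

We prove (U2) by induction on $s$, passing from $W_s(R,r+1)$ to $W_s(R,r)$. For $s=0$, use \eqref{eq:mult} and \eqref{eq:cut}. For $s\ge1$, a cut between the factors is immediate. A cut inside an optional factor is handled by the induction hypothesis.

Suppose the cut falls inside a word $y_i=y'y''$ of the run. By induction $b_i\le b'b''$ with $(y',b'),(y'',b'')\in W_{s-1}(R,r)$. These pairs cover at rank $sR\le t-2$. Let $(u,p)$ and $(v,p')$ be the $(t-2)$-closures of the parts of the run before and after position $i$, omitting either if it is empty. Apply \eqref{eq:cut} between $y'$ and $y''$, and then once in each half. This shows that the pattern of the $t$-closure is at most $pb'\cdot b''p'$. Since $t-2\ge sR+2r$, the left optional factor times $(uy',pb')$ lies in $W_s(R,r)$, and likewise on the right. A cut between two words of the run is treated in the same way, without $b'$ and $b''$.
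\end{proof}

\subsection{Every stage is good}

\begin{lemma}\label{lem:good}
Each $\cW^s$ is $(j-1)$-good.
\end{lemma}
\begin{proof}
We have $\cW^0_r\subseteq\cU[j\to\cV]_r$, so the case $s=0$ follows from Lemma~\ref{lem:basic}. Let $s\ge1$, assume that $\cW^{s-1}$ is $(j-1)$-good, and fix a $(j-1)$-list $\be$.

Let $\ext_r(x,a)$ be $a$ with $\Suc_r^{i,\cV'}(x)$ added as $i$-children, for every $(i,\cV')$ in $\be$. It is monotone in $a$ and decreases with $r$. By \eqref{eq:mult} and \eqref{eq:cut},
\begin{equation}\label{eq:ext}
\ext_{r+1}(xy,ab)\le\ext_r(x,a)\,\ext_r(y,b).
\end{equation}
We must find $r$ such that $\ext_r(x,c)$ is derivable for all $(x,c)\in\cW^s_r$.

\medskip\noindent\emph{Parameters.}
Let $\cY=(\cW^{s-1})^+[\be]$. By Proposition~\ref{prop:plus} for $j-1$ and Lemma~\ref{lem:basic}(b), $\cY$ is $(j-1)$-good. If $j\ge2$, it is in particular $(j-2)$-good. Since $\cV$ is $(j-1)$-good, $\cV[j-1\to\cY]$ is then $0$-good.

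Choose $r_0$ so that all patterns in $\cY_{r_0}$, in $\cV_{r_0}$ and, if $j\ge2$, in $\cV[j-1\to\cY]_{r_0}$ are derivable. Let $\omega\ge2$ be an idempotent exponent for a finite semigroup containing the patterns of $\cY$, and let $r_1=r_0+3\omega$. Let $\gamma$ be a morphism from $B^+$ onto a finite semigroup $\Gamma$ that recognizes every member of $\cC_{i,r_1}$ for $i\le j-1$. Then $\ext_{r_1}(x,a)$ depends only on $\gamma(x)$ and $a$. Take $K=K(\cP\times\Gamma)$ from Fact~\ref{fact:blocks}, and set $r=r_1+K+3$.

\medskip\noindent\emph{Splitting into blocks.}
Let $(x,c)\in W_s(R,r)$ be built from the $t$-closure of a tame run. Split the run by applying Fact~\ref{fact:blocks} to the elements $(b_i,\gamma(y_i))$. Put $t'=t-K$, so that
\[
t'-2\ge sR+r_0+1 .
\]
By \eqref{eq:cut}, the pattern of the $t$-closure is at most the product of the patterns of the $t'$-closures of the blocks. By \eqref{eq:ext}, (R2) and (R3), it suffices to derive $\ext_{r_1}$ of each optional factor and of the $t'$-closure of each block.

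The optional factors and the closures of one-element blocks lie in $W_{s-1}(R,r)$. For these, $\ext_{r_1}$ is at most a pattern in $\cY_{r_0}$, so it is derivable.

\medskip\noindent\emph{An idempotent block.}
Consider a block with at least three elements. Let $(y,a)$ be its first element, $(y',b)$ its last, and $(v,p)$ the product of those in between. Put $w=yvy'$ and $e=apb$. Both $e$ and $\gamma(w)$ are idempotent, and tameness gives $ea=a$ and $be=b$. We must derive $\ext_{r_1}(w,e)[j\to\Suc_{t'}(w)]$. Define
\[
\hat a=\ext_{r_0}(y,a),\qquad \hat p=\ext_{r_0}(v,p),\qquad \hat b=\ext_{r_0}(y',b),\qquad f=(\hat a\hat p\hat b)^\omega .
\]
The first three occur in $\cY_{r_0}$. So $f$ is derivable and idempotent, and $f\ge e$. Since $\gamma(w)=\gamma(w^\omega)$, cutting $w^\omega$ into $3\omega$ parts gives
\[
\ext_{r_1}(w,e)=\ext_{r_1}(w^\omega,e^\omega)\le f .
\]
It remains to derive $f[j\to\Suc_{t'}(w)]$. By Lemma~\ref{lem:many}, it is enough to bound each $\mu\in\Suc_{t'}(w)$ by some $\nu\mu^*\nu'$, where $\nu,\nu'\in E_j(f)$ and $\mu^*[j-1\to f]$ is derivable.

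By \eqref{eq:cut}, $\mu\le\mu_1\mu_2\mu_3$, where $\mu_1,\mu_2,\mu_3$ belong to $\Suc_{t'-2}$ of $y,v,y'$ respectively. The patterns $a$ and $b$ cover at rank $sR$. Hence $\mu_1\in E_j(a)=E_j(ea)$ and $\mu_3\in E_j(b)=E_j(be)$. We can therefore write
\[
\mu_1\le\nu\alpha,\qquad\mu_3\le\beta\nu',\qquad\text{with }\nu,\nu'\in E_j(e)\subseteq E_j(f),\ \alpha\in E_j(a),\ \beta\in E_j(b).
\]
Let $\mu^*=\alpha\mu_2\beta$ and $a^*=(\hat a\hat p\hat b)^{\omega-1}\hat a$. The pattern $a^*$ is derivable, $a^*\ge ea=a$, and $a^*\hat p\hat b=f$. By (R4), both $\alpha[j-1\to a^*]$ and $\beta[j-1\to\hat b]$ are derivable.

For the middle factor, there is $(z,\mu_2)\in\cV_{r_0}$ with $v\preceq_{j,r_0+1}z$. If $j=1$, then $\mu_2[0\to\hat p]=\mu_2$ is derivable. If $j\ge2$, then $z\preceq_{j-1,r_0}v$ by Fact~\ref{fact:pre}(c), and $(v,\hat p)\in\cY_{r_0}$. So $\mu_2[j-1\to\hat p]$ occurs in $\cV[j-1\to\cY]_{r_0}$, and it is derivable.

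Multiplying these three patterns and using \eqref{eq:mult}, we derive $\mu^*[j-1\to f]$. Since $\mu\le\nu\mu^*\nu'$, the proof is complete.
\end{proof}

\subsection{Finitely many stages suffice}\label{sec:exhaust}

List the $\mathcal J$-classes of $\cP$ as $J_1,\dots,J_H$, so that a factor of an element never lies in a later class than the element itself. Each $I_s=J_{s+1}\cup\dots\cup J_H$ is an ideal, with $I_0=\cP$ and $I_H=\emptyset$.

\begin{lemma}\label{lem:exhaust}
Let $(x,a)\in\cU^+_r$, $R=2r+4$ and $0\le s\le H$. There is a run $(y_1,b_1),\dots,(y_m,b_m)$ over $W_s(R,r)$ with $x=y_1\cdots y_m$ and $a\le b_1\cdots b_m$, in which $b_i\in I_s$ for all $i<m$.
\end{lemma}
\begin{proof}
For $s=0$, write $(x,a)$ as a product over $\cU_r$ and add $\Suc_r$ to each factor.

Given the run for $s-1$, we regroup it from left to right. It suffices to replace a nonempty initial segment by one element of $W_s(R,r)$, with the same word and a pattern at least as large. This pattern must lie in $I_s$ unless the segment is the whole run. We then repeat on the rest of the run.

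If $m=1$ or $b_1\in I_s$, take the first element alone. Otherwise $b_1\in J_s$. Put $t=sR+2r$ and $\pi_n=b_1\cdots b_n$. Define $c_1=\pi_1$, $c_2=\pi_2$ and
\[
c_n=b_1\cdot(b_2\cdots b_{n-1})[j\to\Suc_t(y_2\cdots y_{n-1})]\cdot b_n\qquad(n\ge3).
\]
Then $c_n\ge\pi_n$, and $c_n$ covers $y_1\cdots y_n$ at rank $t+2$. Let $n\le m-1$ be largest such that $\pi_n\in J_s$ and $c_n=\pi_n$. It exists because $n=1$ qualifies.

Every product of consecutive terms among $b_1,\dots,b_n$ lies in $I_{s-1}$ and is a factor of $\pi_n$, so it lies in $J_s$. If such a product $e=b_i\cdots b_{i'}$ is idempotent, stability gives $b_i\in e\cP^1$ and $b_{i'}\in\cP^1e$. Thus the first $n$ elements form a tame run. In particular $(y_1\cdots y_{n+1},c_{n+1})\in W_s(R,r)$. We replace the first $n+1$ elements, in one of three ways.
\begin{enumerate}
\item If $n+1=m$, use $c_{n+1}$.
\item If $n+1<m$ and $\pi_{n+1}\notin J_s$, then $\pi_{n+1}\in I_s$, and we use $\pi_{n+1}$. This is allowed because $\pi_n=c_n$ covers at rank $t+2\le(s+1)R-2$. So $\pi_n$ is the pattern of the $(t+2)$-closure of the first $n$ elements, and $b_{n+1}$ serves as the right factor.
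\item If $n+1<m$ and $\pi_{n+1}\in J_s$, use $c_{n+1}$. By maximality of $n$, we have $c_{n+1}\ne\pi_{n+1}$. Both begin with $b_1$ and end with $b_{n+1}$, and these two elements lie in $J_s$. If $c_{n+1}$ were in $J_s$, stability would give $c_{n+1}\in\pi_{n+1}\cP^1$ and $\pi_{n+1}\in\cP^1c_{n+1}$, contradicting Fact~\ref{fact:H}. Hence $c_{n+1}\in I_s$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plus}]
Given $r$, let $R=2r+4$ and $r'=(H+1)R$. An element of $\cU^+[j\to\cV]_{r'}$ has the form $(x,a[j\to T])$, with $(x,a)\in\cU^+_r$ and $T\subseteq\Suc_{r'}(x)$. Since $I_H$ is empty, Lemma~\ref{lem:exhaust} gives a single pair $(x,b)\in W_H(R,r)$ with $a\le b$. By Lemma~\ref{lem:stages}, $b$ covers $x$ at rank $r'$, so $a[j\to T]\le b$. The number $H$ does not depend on $r$. Lemmas~\ref{lem:good} and~\ref{lem:basic}(c) now give \eqref{eq:goal}.
\end{proof}

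\section{Proofs of main theorems}

Let $h:A^*\to M$ be a morphism to a finite monoid that recognizes $K_1$ and $K_2$. The sets $h(A^n)$ are the powers of $h(A)$, so some $d\ge1$ satisfies $h(A^d)=h(A^{2d})$. Take $B=A^d$ and $S=h(A^d)$, and let $\eta$ be induced by $h$. Each word of length at least $d$ factors uniquely as $uw$, with $u\in B^+$ and $|w|<d$. The tail $w$ may be empty.

\begin{lemma}\label{lem:define}
If $L\in\cC_{k,r}$ and $|w|<d$, then $Lw\in\Sigma_k[\reg]$.
\end{lemma}
\begin{proof}
For $j\ge1$ and $L\in\cC_{j,r}$, we build a $\Sigma_j$ formula saying that the factor from position $x\equiv1$ to position $y\equiv0\pmod d$ lies in $L$. A letter of $B$ is described existentially, using the successor relation. A concatenation quantifies existentially over a cut at a multiple of $d$. The complement of a member of $\cC_{j-1,r}$ is $\Pi_{j-1}$. Unions and intersections preserve $\Sigma_j$. Finally, state existentially that $x$ is first and that $y$ is followed by exactly $w$.
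\end{proof}

\subsection{$\Sigma_k$ circuits}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
Take $r$ from Proposition~\ref{prop:complete} with $m=1$. For each tail $w$, let $L_w$ be the smallest member of $\cC_{k,r}$ containing $\{u\in B^+:uw\in K_1\}$. It consists of the words $v$ with $u\preceq_{k,r}v$ for some such $u$.

Form the union of the languages $L_ww$ and of the words of $K_1$ shorter than $d$. It contains $K_1$ and belongs to $\Sigma_k[\reg]$. By hypothesis it meets $K_2$. So there are $u\preceq_{k,r}v$ and $w$ with $uw\in K_1$ and $vw\in K_2$, and the pattern $\eta(u)[k\to\eta(v)]$ is derivable.

For large $\ell$, apply Proposition~\ref{prop:sound} with $q=\lfloor\ell^{1/c}\rfloor$, and append $w$ to the two random words. They lie in $K_1$ and $K_2$ respectively and have length $n=d\ell+|w|$. A $\Sigma_k(q)$ function on $A^n$ restricts to one on $B^\ell$. The theorem follows with $\delta=1/(2c)$.
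\end{proof}

\subsection{Boolean combinations}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
Take $r$ from Proposition~\ref{prop:complete} for paths with $m'=2\cdot8^m+1$ edges. Repeat the previous argument, now letting $L_w$ be the smallest Boolean combination of members of $\cC_{k,r}$ containing $\{u:uw\in K_1\}$. We obtain $u\preceq_{k,r}v\preceq_{k,r}u$ with $uw\in K_1$ and $vw\in K_2$. So the path with alternating values $\eta(u),\eta(v),\dots$ is derivable.

For infinitely many $n$ this gives random words $X_0,\dots,X_{m'}\in A^n$, alternately in $K_1$ and $K_2$, with $X_i\sqsubseteq_k^{q,1/q}X_{i+1}$ and $q=n^{\Omega(1)}$. Suppose that a Boolean combination $F$ of $f_1,\dots,f_m\in\Sigma_k(\lfloor q/m\rfloor)$ separates the languages at length $n$. Each product $f_T=\prod_{i\in T}f_i$ lies in $\Sigma_k(q)$. Moreover $F=\sum_Tc_Tf_T$ with $\sum_T|c_T|\le4^m$.

At each step along the path, $\E F$ changes by $1$, so some $\E f_T$ changes by at least $4^{-m}$. No $\E f_T$ drops by more than $1/q$. For large $q$, the sum $\sum_T\E f_T$ thus rises by at least $4^{-m}/2$ at each step. It stays in $[0,2^m]$, which contradicts the choice of $m'$.
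\end{proof}

\subsection{Decidability}\label{sec:decide}

\begin{proof}[Proof of Theorem~\ref{thm:decide}]
We may assume that $K_1$ and $K_2$ are disjoint. Separability is recursively enumerable: list the sentences and test each one by converting it to an automaton. The derivable patterns are also recursively enumerable. It suffices to express inseparability in terms of them.

\medskip\noindent\emph{The class $\Sigma_k[\reg]$.}
The languages are inseparable if and only if some $s[k\to t]$ is derivable with $s\,h(w)\in h(K_1)$ and $t\,h(w)\in h(K_2)$ for a tail $w$. The forward direction is in the proof of Theorem~\ref{thm:first}. The converse follows from Proposition~\ref{prop:sound}, since a separator gives functions in $\Sigma_k(O(\log n))$.

\medskip\noindent\emph{The class $\Sigma_k[<]$.}
For $k=1$, the least possible separator is the closure of $K_1$ under inserting letters, which is computable. Let $k\ge2$. Choose $h$ onto $M$, with only the empty word mapped to $1$. This time take $B=A\sqcup M$ and $S=M$, with $\eta$ equal to $h$ on $A$ and to the identity on $M$. We claim that the languages are inseparable if and only if $s[k\to t]$ is derivable for some $s\in h(K_1)$ and $t\in h(K_2)$.

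Suppose there is a separator. Replace each letter of $B$ by a word over $A$ of the same value, padded with blanks to a common length. Relativize the separating sentence to the nonblank positions. This gives $\Sigma_k(O(\log n))$ functions, so by Proposition~\ref{prop:sound} no such pattern is derivable.

For the converse, take $r$ from Proposition~\ref{prop:complete} with $m=1$. By induction on the definition of $\cC_{1,r}$, there is an integer $\Delta$ with the following property. In each word of each $L\in\cC_{1,r}$ one can mark fewer than $\Delta$ positions, so that replacing any one unmarked position by any word keeps the result in $L$. Let $\square\in B$ be the letter $1\in M$, and put
\[
\pad(a_1\cdots a_n)=a_1\square^\Delta a_2\cdots\square^\Delta a_n,\qquad
L_{i,i'}=\{u\in A^+:\square^i\pad(u)\square^{i'}\in L\}\quad(0\le i,i'\le\Delta).
\]
We show that for $L\in\cC_{j,r'}$, with $j\ge1$ and $r'\le r$, membership of the factor from $x$ to $y$ in $L_{i,i'}$ is expressed by a $\Sigma_j[<]$ formula in $x,y$.

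Let $j=1$. Every gap $\square^\Delta$ contains an unmarked position. So $L_{i,i'}$ is closed under inserting a letter between two consecutive letters. By Higman's lemma it is a finite union of single letters and languages $a_1A^*a_2\cdots A^*a_n$, as required.

For $j\ge2$, use induction on $r'$. Only concatenation needs comment. The cut in a word of $LL'$ falls in the leading blanks, in the trailing blanks, or in a gap. The first two cases reduce directly to $L'$ or to $L$. The third gives the languages $L_{i,g}L'_{\Delta-g,i'}$ for $0\le g\le\Delta$. These are $\Sigma_j[<]$ because adjacency of positions is $\Pi_1$.

Being first or last is also $\Pi_1$, so $L_{0,0}\in\Sigma_k[<]$ for every $L\in\cC_{k,r}$. Apply this to the smallest $L$ containing $\pad(K_1)$. If there is no separator, then $\pad(u)\preceq_{k,r}\pad(v)$ for some $u\in K_1$ and $v\in K_2$. Hence $h(u)[k\to h(v)]$ is derivable, which proves the claim.

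\medskip\noindent\emph{The class $\Sigma_k[<,+1,\mathrm{first},\mathrm{last}]$.}
Place and Zeitoun \cite{PZ20} give, for every $k$, an effective reduction from separation for this class to separation for $\Sigma_k[<]$.
\end{proof}

\end{document}
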